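# Bose–Einstein Condensation and the Mott Transition of the Bose–Hubbard Model in High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the phase diagram of the nearest-neighbour Bose–Hubbard model in high dimension, with the thermodynamic limit taken first. At every point of the mean-field superfluid phase, at zero or positive temperature, the model has off-diagonal long-range order in all sufficiently large finite dimensions. Its condensate density converges to the Gutzwiller value as $d\to\infty$. Conversely, in every dimension, the one-particle density matrix decays exponentially throughout the mean-field normal phase, and the true Mott lobes contain the mean-field lobes. The phase boundary therefore converges to the one predicted by Fisher, Weichman, Grinstein and Fisher. We assume neither weak interaction nor low density, and we do not use reflection positivity in space.

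## 1 Introduction

The Bose–Hubbard model is the standard example of a transition between a superfluid and a Mott insulator. Its phase diagram was predicted in [13] by mean-field theory: insulating lobes of integer density are surrounded by a Bose–Einstein condensate. Rigorous work has approached this picture from three sides.

1. *Condensation.* Reflection positivity gives long-range order for hard-core bosons at half filling [2, 9, 15], but it is not known to apply at finite repulsion. Recent preprints [20] prove condensation in the thermodynamic limit for dilute continuum gases at zero and very low temperature. They do not locate the transition.

2. *The insulator.* Perturbation theory gives Mott phases at small hopping [4, 7]. For a model with at most two particles per site, Fernández, Fröhlich and Ueltschi [12] find the boundary of the first lobe to leading order in the hopping. They leave open whether there is a condensate on the other side.

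3. *Mean-field limits.* Bru and Dorlas [6] solve the model on the complete graph. For nearest-neighbour hopping, Farhat, Périce and Petrat derive the mean-field dynamics [10] and ground state energy [11] as $d\to\infty$, with the phase transition as their motivation. Energies and local limits cannot distinguish a condensate from a state whose phase varies slowly in space, so they give no transition in any finite dimension.

We prove that the transition occurs in large finite dimension. Mean-field theory gives both its position and its order parameter as $d\to\infty$.

Several of our tools have earlier sources. Second moment estimates over random paths with few intersections go back to Benjamini, Pemantle and Peres [3]. They were applied to moving the points of a perturbed lattice in [21], and to long-range order in [1, 14]. The preprints [20] apply them to the Bose gas, by reading condensation as an overlap of measures built from the square root of the Gibbs state. We use the same principle. There, every cell contains many weakly interacting particles that are easy to move. Here the interaction is strong, and the condensate may be arbitrarily small. The new ingredients are a source of mobility that persists up to the critical point, namely the entropy of the matching between departure and arrival sites of jumps, and a way of recovering the exact condensate density from a coupling.

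## 2 The Model and Main Results

### 2.1 Model

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$ and graph distance $|x-y|$. Put $P_{xy}=\frac1{2d}\mathbb 1_{x\sim y}$. On $\ell^2(\mathbb N)^{\otimes\Lambda}$, with the usual operators $a_x$, $a_x^*$ and $\mathcal N_x=a_x^*a_x$, we consider
$$H=-J\sum_{x,y}P_{xy}a_x^*a_y+\sum_xv(\mathcal N_x),\qquad v(n)=\tfrac U2n(n-1)-\mu n ,$$
where $J,U>0$ and $\mu\in\mathbb R$. This is the Hamiltonian of [10], with $\mu$ shifted by $J$.

For $T=1/\beta>0$ let $\Gamma=e^{-\beta H}/Z$ be the Gibbs state, with expectation $\langle\cdot\rangle$. For $T=0$ we take its limit at fixed $\Lambda$. The condensate density is
$$\varrho_{d,L}=\frac1{|\Lambda|^2}\sum_{x,y}\langle a_x^*a_y\rangle ,$$
and *condensation* means $\liminf_{L\to\infty}\varrho_{d,L}>0$.

The mean-field model is described by
$$p(h)=T\log\operatorname{Tr}e^{-\beta(v(\mathcal N)-h(a+a^*))},\qquad \Phi(s)=Js^2-p(Js),$$
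again with the limit taken at $T=0$. Let $q_n\propto e^{-\beta v(n)}$ be the law of the occupation of an isolated site, and $\bar n$ its mean. The susceptibility of an isolated site is
$$\chi=\sum_{n\ge0}(n+1)\frac{q_n-q_{n+1}}{Un-\mu},$$
where the quotient is read as $\beta q_n$ if $\mu=Un$. At $T=0$ we have $\chi=\infty$ for $\mu\in\{0,U,2U,\dots\}$. Otherwise $v$ has a unique minimizer $n_0$ on $\mathbb N$, and
$$\chi=\frac{n_0+1}{Un_0-\mu}+\frac{n_0}{\mu-U(n_0-1)},$$
the second term being absent if $n_0=0$.

We show in Section 3 that $\Phi$ has a unique minimizer $\alpha$ on $[0,\infty)$, and that $\alpha>0$ if and only if $J\chi>1$. At $T=0$, $\alpha$ is the order parameter of the optimal Gutzwiller product state.

### 2.2 Main Results

**Theorem 1.** *For every compact set $\mathcal K$ of parameters $(T,J,U,\mu)\in[0,\infty)\times(0,\infty)^2\times\mathbb R$,*
$$\lim_{d\to\infty}\ \sup_{L\ge e^d}\ \sup_{\mathcal K}\ |\varrho_{d,L}-\alpha^2|=0 .$$
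*In particular, if $J\chi>1$, there is condensation in every sufficiently large dimension.*

The second result holds in all dimensions.

**Theorem 2.** *Let $d\ge1$, $L\ge 3$ and $J\chi<1$. Then*
$$0\le\langle a_x^*a_y\rangle\le\frac{\bar n+1}{1-J\chi}\,(J\chi)^{|x-y|}.$$
*If $T=0$, the ground state of $H$ is unique and has exactly $n_0|\Lambda|$ particles.*

**Corollary 3.** *Fix $T\ge0$, $U$ and $\mu$. Let $J_c(d)$ be the infimum of the values of $J$ with condensation. Then $J_c(d)\ge1/\chi$ for all $d$, and $J_c(d)\to1/\chi$ as $d\to\infty$.*

**Remark.** At $T=0$ the region $J\chi<1$ consists of the vacuum phase and the lobes of [13], with tips at $U/J=(\sqrt{n_0}+\sqrt{n_0+1})^2$. Suppose $J\chi<1$ for $\mu\in(\mu_-,\mu_+)$. By Theorem 2, the $N$-particle ground state energies then satisfy $E_{N+1}+E_{N-1}-2E_N\ge\mu_+-\mu_-$ at $N=n_0|\Lambda|$. So the lobes are incompressible and have a charge gap. Between them, Theorem 1 gives condensation at arbitrarily large $U/J$.

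**Remark.** The dimension needed for condensation is not explicit and depends on the parameters. We make no claim about condensation for $d=3$.

The proof of Theorem 1 uses the worldline representation. When $J\chi>1$, a positive fraction of the sites take part in a jump near time zero. We reveal which sites lose a particle and which gain one, but hide the matching between them and the jump times. The configuration at time zero then splits into independent contributions from large boxes, and a particle can be displaced inside each box at low cost. Rare short excursions of single particles connect different boxes. Passing a particle along a random chain of boxes and excursions moves it across the torus, while barely changing the law of the configuration. This forces the phases at the two ends to agree.

Section 3 treats the one-site model, and Section 4 collects preliminary estimates. Theorems 1 and 2 are proven in Sections 5 and 6.

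## 3 The Mean-Field Model

Let $T>0$. Let $\mathcal X$ be a finite set of *marks*, that is, operators $a$ or $a^*$ placed at distinct times in $[0,\beta)$. We write $I(\mathcal X)\ge0$ for the time-ordered one-site trace of $e^{-\beta v(\mathcal N)}$ with these operators inserted.

A colouring $\mathcal X=\mathcal X_1\sqcup\mathcal X_2$ is *compatible* with a pairing of $\mathcal X$ if paired marks of different type have the same colour, and paired marks of the same type have different colours. The following identity is related to the loop representations of [23] and to the Griffiths inequalities of [19].

**Lemma 4.** *There are weights $w(\pi)\ge0$, indexed by the pairings of $\mathcal X$, such that for every colouring*
$$I(\mathcal X_1)I(\mathcal X_2)=\sum_{\pi\text{ compatible}}w(\pi).$$

*Proof.* The left side is a trace over two modes $a_1,a_2$ with Hamiltonian
$$v(\mathcal N_1)+v(\mathcal N_2)=v(\mathcal N_1+\mathcal N_2)-\frac U4\sum_{c\ne c'}a_c^*a_{c'}^*\sum_{e\ne e'}a_ea_{e'} .$$
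Fix the total particle number $k$ at time zero. The total number at every time is then independent of the colouring. Expand in the last term. Each summand is a positive scalar times the trace, over the $k$-particle space, of a word in creation and annihilation operators.

Multiply such a trace by $z^k$ and sum over $k$. Wick's theorem evaluates the result, with prefactor $(1-z)^{-2}$ and contractions $\delta_{cc'}/(1-z)$ or $z\delta_{cc'}/(1-z)$. All Taylor coefficients are nonnegative. Hence the trace is a nonnegative combination of products of Kronecker deltas, each joining a creation to an annihilation operator.

Now sum over the internal colours. The deltas and the constraints $c\ne c'$, $e\ne e'$ form closed loops, which give nonnegative factors, and open strands, which pair the marks. Along a strand, each constraint reverses both the colour and the orientation. So the strands impose exactly the compatibility condition. ∎

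**Proposition 5.** *The function $\Phi$ has a unique minimizer $\alpha\ge0$. It is continuous in the parameters, and it is positive if and only if $J\chi>1$. Every one-site state $\gamma$, with entropy $S(\gamma)$, satisfies*
$$\operatorname{Tr}(\gamma v)-TS(\gamma)-J|\operatorname{Tr}\gamma a|^2\ \ge\ \Phi(|\operatorname{Tr}\gamma a|),\tag{1}$$
*and the minimum of the left side is $\Phi(\alpha)$.*

*Proof.* For $T>0$ the Dyson series of $z(h,k)=\operatorname{Tr}e^{-\beta(v-ha^*-ka)}$ is an entire function of $hk$. Expand $z(h,h+t)z(h,h-t)$ for $|t|\le h$, apply Lemma 4, and sum over colourings. A pair of annihilation marks contributes $2(h^2-t^2)$, and every other pair contributes $2h^2$. The product is therefore at most $z(h,h)^2$. Thus $s\mapsto p(\sqrt s)$ is concave, and this persists at $T=0$.

It follows that $s\mapsto\Phi(\sqrt s)$ is convex. It is analytic for $s>0$, also at $T=0$, where the ground state is simple by Perron–Frobenius. It tends to infinity because $p(h)\le C(1+h^{4/3})$. So its minimizer is unique. By perturbation theory its right derivative at zero is $J-J^2\chi$. Continuity of $\alpha$ follows from uniqueness and the joint continuity of $p$.

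Inequality (1) is the Gibbs variational principle for $v-J(ma^*+\bar ma)$, with $m=\operatorname{Tr}\gamma a$. For the Gibbs state of $v-J\alpha(a+a^*)$, the left side of (1) equals $\Phi(\alpha)-J(m-\alpha)^2\le\Phi(\alpha)$. ∎

## 4 Preliminaries

By compactness and continuity, it suffices to prove Theorem 1 along a sequence $d\to\infty$ with $L\ge e^d$, $T>0$ and convergent parameters. The limit of $T$ may be zero. We fix such a sequence in Sections 4 and 5. There, $\alpha$ denotes the limiting order parameter, $o(1)$ refers to $d\to\infty$, and $d$ is taken large. Constants $c,C$ are independent of $d$.

### 4.1 Worldlines and A Priori Bounds

The Dyson expansion in the hopping writes $Z$ as an integral over $\beta$-periodic trajectories $\omega=(\eta_t)$ in $\mathbb N^\Lambda$. Each trajectory has finitely many *jumps*, in which one particle moves to a neighbouring site. The *level* of a jump at one of its two ends is the larger of the occupations of that site before and after the jump. With respect to Lebesgue measure on the jump times, the weight is
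$$w(\omega)=\Big(\frac J{2d}\Big)^{\#\text{jumps}}\prod_x\Big(e^{-\int_0^\beta v(\eta_t(x))dt}\prod_{\text{jumps at }x}\sqrt{\text{level at }x}\Big).\tag{2}$$
Let $\mathbb P$ be the normalized measure. We fix $\tau<\beta/4$, independent of $d$, and call $[-\tau,\tau]$ the *window*.

If $H'$ has partition function $Z'$, Hölder's inequality gives
$$Z^{-1}\operatorname{Tr}\big(e^{-2\tau H'}e^{-(\beta-2\tau)H}\big)\le(Z'/Z)^{2\tau T}.\tag{3}$$
When $H'$ differs from $H$ in its jump amplitudes and diagonal terms, the left side is the expectation of the corresponding change of weight in the window.

**Lemma 6.** *Consider Hamiltonians with symmetric hopping amplitudes $0\le J_{xy}\le C_0P_{xy}$ and local parameters $U/2\le U_x\le U$, $|\mu_x|\le C_0$. In their Gibbs states $\langle\mathcal N_x^2\rangle\le C$. Consequently, $T\log Z$ is $C$-Lipschitz in these parameters for the $\ell^1$ norm.*

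*Proof.* Using $\beta E\ge1-e^{-\beta E}$ in an eigenbasis gives $\langle a_x^*[H,a_x]\rangle\ge T\langle a_x^*a_x-a_xa_x^*\rangle=-T$. That is,
$$U_x\langle\mathcal N_x(\mathcal N_x-1)\rangle\le T+\mu_x\langle\mathcal N_x\rangle+\sum_yJ_{xy}\langle a_x^*a_y\rangle\le T+2C_0\max_y\langle\mathcal N_y\rangle .$$
At a site attaining the maximum, Jensen's inequality bounds that maximum. The same inequality then bounds all second moments, and hence all derivatives of $T\log Z$. ∎

Let $N_x$ be the number of jumps at $x$ in the window. The *load* of $x$ is
$$Y_x=N_x+\max_{|t|\le\tau}\eta_t(x)\le2N_x+\frac1{2\tau}\int_{-\tau}^\tau\eta_t(x)\,dt .$$
For $S\subset\Lambda$, increase the chemical potential on $S$ and the hopping on the edges meeting $S$. Then (3) and Lemma 6 give
$$\mathbb E\exp\Big(c\sum_{x\in S}Y_x\Big)\le C^{|S|}.\tag{4}$$
In particular, every moment of $\mathcal N_x$ is bounded uniformly in $d$.

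### 4.2 Local Order

Let $g=\lceil d^{1/5}\rceil$, and let $\Sigma$ be a set of $g$ coordinate vectors. Put
$$A_x=\frac1g\sum_{s\in\Sigma}a_{x+s},\qquad B_x=\sum_yP_{xy}a_y,\qquad\Psi=\Gamma^{1/2}.$$
We write $X\approx Y$ if $\|(X-Y)\Psi\|\to0$ in Hilbert–Schmidt norm. All operators below are polynomials of bounded degree whose coefficients have bounded $\ell^1$ norm. For these, $X\approx0$ implies $YX\approx0$, by the moment bounds and $\|YX\Psi\|^2\le\|X\Psi\|\,\|Y^*YX\Psi\|$.

**Proposition 7.** *For $y\sim x$ we have $A_x\approx B_x\approx B_y$, and likewise for the adjoints. Moreover, $A_x^*A_x\approx A_xA_x^*\approx\alpha^2$. The number of jumps leaving $x+\Sigma$ in the window is $(2\tau J\alpha^2+o(1))g$ with probability $1-o(1)$.*

*Proof.* We condition on a few measurements, as in [5]. Select each site independently with probability $\theta=d^{-1/10}$. Measure the selected sites with the coherent state resolution $\pi^{-1}|z\rangle\langle z|\,d^2z$. Let $z_y$ be the outcomes, with $z_y=0$ at unselected sites. Let $\gamma_y$ be the conditional state of an unselected site, and the vacuum at a selected site. Put $m_y=\operatorname{Tr}\gamma_ya$.

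Let $Q$ be the averaging kernel of $A$ or of $B$, and put $\phi^Q=Qz/\theta$. Expand the mean square of
$$\sum_yQ_{xy}\big(\mathbb 1_{y\text{ unselected}}\,a_y-z_y/\theta\big).$$
Distinct sites $y,y'$ contribute $\theta^2Q_{xy}Q_{xy'}\langle a_y^*a_{y'}\rangle$, and the diagonal terms sum to $O(1/(\theta g))$. Hence $\mathbb E|\phi^Q_x-(Qm)_x|^2\to0$. In particular,
$$(1-\theta)\langle a_x^*B_x\rangle=\mathbb E\,\bar m_x\phi^P_x=\mathbb E\,\bar m_x(Pm)_x+o(1).$$

Measurement decreases mutual information [17], and the one-site entropies are bounded. With subadditivity this gives $S(\Gamma)/|\Lambda|\le C\theta+\mathbb ES(\gamma_x)$. A product trial state, (1) and the lattice symmetries now yield, for $y\sim x$,
$$\min\Phi\ \ge\ \frac{\langle H\rangle-TS(\Gamma)}{|\Lambda|}\ \ge\ \mathbb E\Phi(|m_x|)+\frac J2\mathbb E|m_x-m_y|^2-o(1).$$
By Proposition 5, $|m_x|\to\alpha$ in probability. Also $\phi_x^Q-m_x$ and $\phi_y^Q-m_x$ tend to zero in $L^2$.

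The expectation of a fixed monomial in the $\phi$'s and their conjugates equals that of the corresponding monomial in $A$, $B$ and their adjoints, up to $O(1/(\theta g))$. Indeed, the terms with distinct sites agree exactly. All moments are therefore bounded, and the operator statements follow.

For the last claim let $k=\frac Jg\sum_{s\in\Sigma}a_{x+s}B_{x+s}^*$, so that $k\approx k^*\approx J\alpha^2$. The number of jumps divided by $g$ has mean $2\tau\langle k\rangle$. Up to $O(1/g)$, its second moment is the double integral over the window of the imaginary-time correlation of $k$ with itself. In an eigenbasis one sees that this correlation is at most $\frac12\langle k^*k+kk^*\rangle$. So the variance tends to zero. ∎

By translation invariance,
$$\varrho_{d,L}=\langle B_0^*B_0\rangle-\frac1{2|\Lambda|}\sum_y\|(B_0-B_y)\Psi\|^2.\tag{5}$$
Thus $\varrho_{d,L}\le\alpha^2+o(1)$. It remains to show that the last term vanishes in the limit. **Until the end of Section 5 we assume $\alpha>0$.**

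### 4.3 From Couplings to Long-Range Order

The matrix elements $\Psi(\sigma)$ are strictly positive on the set $\Omega$ of pairs $\sigma=(\eta,\xi)$ of configurations with equal particle number, and they vanish elsewhere. The probability measure $\nu=\Psi(\cdot)^2$ is the law of $(\eta_0,\eta_{\beta/2})$. For $|x-y|>2$ let $W=\alpha^{-2}A_y^*A_x$. Acting on the first variable, $W$ has a nonnegative kernel on $\Omega$.

**Lemma 8.** *Fix $C_1$. Let $\pi$ be a measure on $\Omega^2$, with marginals $\pi_1$ and $\pi_2$, such that $\pi(\sigma,\sigma')\le C_1\Psi(\sigma')W(\sigma',\sigma)\Psi(\sigma)$. Then, uniformly in $x$, $y$ and $\pi$,*
$$\langle W\rangle\ge1-2\|\pi_1-\nu\|_1-2\|\pi_2-\nu\|_1-o(1).$$

*Proof.* Proposition 7 gives $W^*W\approx WW^*\approx1$. Hence $\Theta=\Psi+W^*\Psi$ satisfies $\|W^*W\Theta-\Theta\|\to0$. Define the pointwise ratios
$$R=\frac{W\Psi}\Psi,\qquad R'=\frac{W^*\Psi}\Psi,\qquad u=\frac\Psi\Theta=\frac1{1+R'},\qquad u'=\frac{W\Psi}{W\Theta},$$
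with $0/0=0$. Under the measure $\Pi(\sigma,\sigma')=(W\Theta)(\sigma')W(\sigma',\sigma)\Theta(\sigma)$, the function $u'(\sigma')$ is the conditional mean of $u(\sigma)$. Since $\|u^2\Theta\|\le1$ and $\langle u^2\Theta,\Theta\rangle=1$,
$$\int(u(\sigma)-u'(\sigma'))^2\,d\Pi=\langle u^2\Theta,W^*W\Theta\rangle-\|W\Psi\|^2\to0 .$$

Fix $0<\epsilon<1/2$. The set where $|WW^*\Psi-\Psi|>\epsilon\Psi$ has $\nu$-measure $o(1)$. It also has $\pi_2$-measure $o(1)$, by Cauchy–Schwarz and $\pi_2\le C_1\Psi\cdot W\Psi$. For $\sigma'$ outside this set, $\pi\le2C_1\Pi$ and $|u'-R/(1+R)|\le\epsilon$. Therefore
$$\int\frac1{1+R'}\,d\pi_1-\int\frac R{1+R}\,d\pi_2\to0 .$$
Let $e=\|\pi_1-\nu\|_1+\|\pi_2-\nu\|_1$. Both $R$ and $R'$ have $\nu$-mean $\langle W\rangle$. Using $t/(1+t)\le(1+t)/4$, we get
$$1-e-o(1)\le\int\Big(\frac R{1+R}+\frac{R'}{1+R'}\Big)d\nu\le\frac{1+\langle W\rangle}2 .\qquad∎$$

### 4.4 Overlaps

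For a random vector $Z\in\mathbb Z^\Lambda$ with law $\nu_Z$, and for $V\subset\Lambda$, put
$$O_Z(x,y)=\sum_{\zeta\in\mathbb Z^\Lambda}\min\{\nu_Z(\zeta+\mathbb 1_x),\nu_Z(\zeta+\mathbb 1_y)\},\qquad\mathcal E_Z(V)=\sum_{x,y\in V}P_{xy}O_Z(x,y).$$
We have $\mathcal E_Z(V)\le|V|$, and removing one site lowers $\mathcal E_Z$ by at most $2$.

Let $(Z_i)$ be a finite independent family of such vectors. A *chain* is a sequence $\gamma=(x_0,i_1,x_1,\dots,i_k,x_k)$ with distinct indices and with $O_{Z_{i_l}}(x_{l-1},x_l)>0$ for all $l$. The inverse of this overlap is the *cost* of $i_l$ in $\gamma$.

**Lemma 9.** *To each chain one can associate a law $\pi_\gamma$ of two families $(z_i)$, $(z_i')$ with $\sum z'_i=\sum z_i-\mathbb 1_{x_0}+\mathbb 1_{x_k}$. The densities $f_\gamma,f'_\gamma$ of its marginals with respect to the law of $(Z_i)$ satisfy*
$$\mathbb E f_\gamma f_{\tilde\gamma},\ \ \mathbb E f'_\gamma f'_{\tilde\gamma}\ \le\prod_{i\in\gamma\cap\tilde\gamma}(\text{cost of $i$ in }\gamma).$$

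*Proof.* Independently for each $i=i_l$, draw $\zeta$ with probability proportional to the minimum in the definition of the overlap. Set $z_i=\zeta+\mathbb 1_{x_{l-1}}$ and $z'_i=\zeta+\mathbb 1_{x_l}$. For the other indices, draw $z_i=z_i'$ from the original law. Each density is a product of independent factors of mean one, and each factor is bounded by its cost. ∎

**Lemma 10.** *For $V\subset\Lambda$ and $\delta>0$ there is $V'\subset V$ such that $\mathcal E_Z(V')\ge\mathcal E_Z(V)-4\delta|V|$ and*
$$\sum_{y\in V}(P^k)_{xy}O_Z(x,y)\ge\delta^{k+1}\qquad\text{for all }x\in V',\ k\ge1 .$$

*Proof.* For $t>0$ let $D(\zeta,t)=\{x\in V:\nu_Z(\zeta+\mathbb 1_x)>t\}$. Let $\lambda$ be counting measure in $\zeta$ times Lebesgue measure in $t$. For $x,y\in V$ we have $\lambda(x\in D)=1$ and $\lambda(x,y\in D)=O_Z(x,y)$.

Delete from $D$, one at a time, any site with fewer than $2d\delta$ remaining neighbours, and call the result $D^\circ$. This lowers $\int\sum_{x,y\in D}P_{xy}\,d\lambda$ by at most $2\delta|V|$. Let $V'=\{x:\lambda(x\in D^\circ)\ge\delta\}$. Intersecting $D^\circ$ with $V'$ loses at most another $2\delta|V|$. Finally, a random walk started in $D^\circ$ stays there for $k$ steps with probability at least $\delta^k$. ∎

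## 5 Proof of Theorem 1

Fix $\varepsilon>0$. We will choose constants $\ell,M,\tau,\kappa,b,\delta$, in this order, independently of $d$. Let
$$r=2^m\in[d^{3/5},2d^{3/5}),\qquad R_j=5\cdot2^j\quad(0\le j\le m),\qquad d_1=2+2rg=o(d).$$
The first $d_1$ coordinates are called *vertical*, and the others *horizontal*. Let
$$F_0=\{0\}^{d_1}\times\{0,\dots,\ell-1\}^{d-d_1}.$$
A *box* is a translate of $F_0$ by a vector whose horizontal coordinates lie in $\{0,\ell,\dots,\ell(\lfloor L/\ell\rfloor-1)\}$. The boxes are disjoint, and their horizontal positions form a *coarse torus*. At most a fraction $\vartheta=1/\ell+d_1/d$ of the edges starting in a box leave it.

A family of events $(E_i)$ is *rare* if there is $p=o(1)$ such that $\mathbb P(\bigcap_{i\in\mathcal S}E_i)\le p^{|\mathcal S|}$ for all index sets $\mathcal S$. The termwise union of a fixed number $k$ of rare families is rare, since the pigeonhole principle gives the bound $k2^{|\mathcal S|}p^{|\mathcal S|/k}$.

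### 5.1 Hiding the Matching

A jump in the window is *low* if both its levels are at most $M$, and *high* otherwise. It is *clean* if it is low, both ends lie in one box, and it is the only jump in the window at each end.

For an end $x$ of a clean jump, let $w_x(t)$ be the factor of $x$ in (2) as a function of the jump time. We take $\tau$ so small, given $M$, that $w_x(t)/w_x(0)\in[\frac12,2]$. Independently for each clean jump $x\to y$ at time $t$, declare it *active* with probability
$$\frac{w_x(0)w_y(0)}{4w_x(t)w_y(t)}\,\mathbb 1_{|t|<\tau/2}.$$
Let $D_F$ and $D'_F$ be the sets of departure and arrival sites of the active jumps in the box $F$. The *environment* $\mathcal G$ consists of these sets, all inactive jumps, and the trajectory outside the window.

After this thinning, the weight of an active jump does not depend on its time, and it factorizes over its two ends. Hence the following holds given $\mathcal G$:

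- the active jumps in $F$ form a uniform perfect matching $\varphi:D_F\to D'_F$ along lattice edges;
- their times are uniform on $(-\tau/2,\tau/2)$;
- all these variables are independent.

So $\eta_0$ is a $\mathcal G$-measurable vector plus the sum of the conditionally independent vectors
$$Z_F=\sum_{x\in D_F}\epsilon_x(\mathbb 1_{\varphi(x)}-\mathbb 1_x),$$
where the $\epsilon_x\in\{0,1\}$ are fair coins. We write $O_F$ for the overlap of $Z_F$ given $\mathcal G$, and $\mathcal E(V)=\sum_F\mathcal E_{Z_F}(V\cap F)$.

A *spectator* is a site that is occupied and has no jump throughout $[-\tau/2,\tau/2]$. Spectators and loads are $\mathcal G$-measurable. Given the trajectory except for the times of the clean jumps, these times are independent. Each clean jump is then active with probability at least $1/32$. Its departure site is a spectator with probability at least $1/64$.

A box $F$ is *good* if it satisfies three $\mathcal G$-measurable conditions.

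- **(G1)** $|D_F|\ge\kappa|F|$, and there are at least $(\kappa d)^{|D_F|}$ perfect matchings from $D_F$ to $D_F'$.
- **(G2)** All loads within distance $R_m$ of $F$ are at most $d^3$.
- **(G3)** At most $|F|/d$ sites of $F$ have, within distance $2$ in $F$, at least $\sqrt d$ departure sites of clean jumps but no spectator.

**Proposition 11.** *One can choose $\ell,M,\tau,\kappa$ with the following properties.*

*(a) The expected number of jumps in the window that start in a given box $F$ and are not clean is at most $\varepsilon\tau J\alpha^2|F|$.*

*(b) Suppose that every site is within distance $R_m$ of at most $(2R_m+1)^2$ members of a family of boxes. Then the events that these boxes are not good are rare, uniformly over such families.*

*Proof.* Let $\mathcal S$ be a set of boxes with union $S$. All jumps are counted in the window. In the first three steps, the constants do not depend on $\ell$, $M$ or $\tau$.

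**Many internal jumps.** Let $Z''$ be the partition function with all edges meeting $S$ removed. Let $Z'$ be the one in which the hopping inside the boxes of $\mathcal S$ is multiplied by $\theta\in(0,1)$. Lemma 6 gives $T\log(Z'/Z'')\le C(\theta+\vartheta)|S|$. Next, decouple the boxes by Lemma 6 and use the mean-field product state in each. This gives
$$T\log(Z/Z'')\ge(\Phi(0)-\min\Phi-C\vartheta)|S| .$$
Since $\alpha>0$, the difference $\Phi(0)-\min\Phi$ is bounded below by a positive constant. For small $\theta$ and large $\ell$, (3) yields $\mathbb E\,\theta^{\#\text{internal jumps}}\le e^{-c\tau|S|}$. Hence there is $c_*>0$ such that having fewer than $c_*\tau|F|$ internal jumps is rare.

**Few high jumps.** Put $\hat a=a\mathbb 1_{\mathcal N>M}$, so that $\hat a^*\hat a\le\mathcal N^2/M$. By Cauchy–Schwarz, the high part of $a_x^*a_y+a_y^*a_x$ is at most $CM^{-1/2}(\mathcal N_x^2+\mathcal N_y^2)$. For large $M$, (3) and Lemma 6 give
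$$\mathbb E\exp(\#\text{high jumps meeting }S)\le\exp(C\tau M^{-1/2}|S|).\tag{6}$$

**Few crowded sites.** Let $N'_x$ be the number of low jumps at $x$. If $S'$ contains no two neighbours, the low hopping terms meeting $S'$ have norm at most $2JM|S'|$. So (3) gives $\mathbb E\prod_{x\in S'}z^{N'_x}\le C^{|S'|}$ for $z=1/(\tau M)\ge e$. Expand a product of the inequalities $e^{N\mathbb 1_{N\ge2}}\le1+(e/z)^2z^N$. Using a proper three-colouring of $\Lambda$ and Hölder's inequality, we obtain
$$\mathbb E\exp\Big(\frac13\sum_{x\in S}N'_x\mathbb 1_{N'_x\ge2}\Big)\le\exp(C\tau^2M^2|S|).\tag{7}$$

The number of internal jumps of $F$ that are not clean is at most three times the number of high jumps meeting $F$, plus $\sum_{x\in F}N'_x\mathbb 1_{N'_x\ge2}$. The expected number of jumps leaving $F$ is at most $C\tau\vartheta|F|$. Take $\ell$ and $M$ large, and then $\tau$ small. Jensen's inequality in (6) and (7) proves (a). Markov's inequality shows that having fewer than $c_*\tau|F|/2$ clean jumps is rare.

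By conditional independence of the times and marks, and Chernoff's bound, $|D_F|<c|F|$ is rare for some $c>0$. Failure of (G3) is rare for the same reason, since each site is exceptional with conditional probability at most $(63/64)^{\sqrt d}$.

**Many matchings.** Let $\mathrm{pm}_F$ be the number of perfect matchings, and let $\kappa_0=8\tau/J$. Consider
$$\mathbb E\prod_{F\in\mathcal S}\frac{(\kappa_0d)^{|D_F|}}{\mathrm{pm}_F}.$$
Summing over the matchings cancels the denominators. After integration over the times, each active site of $S$ carries the factor $\tau w_x(0)\le\int_{-\tau}^\tau w_x(t)\,dt$. The result is therefore bounded by part of the expansion of the left side of (3), for
$$H'=H-\sum_{x\in S}(a_x+a_x^*)\ge H-\sum_{x\in S}(\mathcal N_x+1).$$
By Lemma 6 it is at most $e^{C|S|}$. The probability that $|D_F|\ge c|F|$ and $\mathrm{pm}_F<(\kappa d)^{|D_F|}$ for all $F\in\mathcal S$ is thus at most $(\kappa/\kappa_0)^{c|S|}e^{C|S|}$. For small $\kappa$, failure of (G1) is rare.

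**Loads.** If $k$ boxes violate (G2), choose an overloaded site for each. There are at most $e^{Cdk}$ choices, and each contains at least $ckd^{-6/5}$ distinct sites. By (4), the probability is at most $\exp(Cdk-cd^{9/5}k)$. ∎

The next lemma turns the entropy of the matching into overlap. Its first step resembles the entropy proof of Bregman's theorem [22].

**Lemma 12.** *If $F$ is good, $G\subset F$ and $b>1$, then*
$$|D_F\setminus G|\le\frac C{\log b}|D_F|+2b\,(\mathcal E(F)-\mathcal E(G)).$$
*In particular, there is a constant $c_0>0$ such that $\mathcal E(F)\ge c_0|F|$ for every good box.*

*Proof.* We condition on $\mathcal G$. Put $q_{xy}(z)=\mathbb P(\varphi(x)=y\mid Z_F=z)$. The vector $Z_F$ takes at most $4^{|D_F|}$ values. So the conditional entropy of $\varphi$ given $Z_F$ is at least $|D_F|\log(\kappa d/4)$. Subadditivity gives
$$\sum_{x\in D_F}\mathbb E\log\big(2d\,q_{x\varphi(x)}(Z_F)\big)\le|D_F|\log(8/\kappa).$$
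The negative part of each logarithm has mean at most $1$. Call $x$ *unpredictable* if $q_{x\varphi(x)}\le b/2d$ at both values of $Z_F$ obtained by setting $\epsilon_x$ to $0$ or $1$. Flipping a coin preserves the law. By Markov's inequality, the expected number of other sites in $D_F$ is at most $C|D_F|/\log b$.

Consider the event that $\varphi(x)=y$ and that these two values are $\zeta+\mathbb 1_x$ and $\zeta+\mathbb 1_y$. It is independent of $\epsilon_x$. Its probability is therefore at most $2\nu_{Z_F}(z)q_{xy}(z)$ for each of the two values $z$. Summing over $\zeta$ and $y$,
$$\mathbb P(x\text{ is unpredictable})\le2b\sum_yP_{xy}O_F(x,y).$$
Now sum over $x\in D_F\setminus G$, noting that $O_F(x,y)=0$ for $x\neq y$ unless both sites lie in $D_F\cup D'_F$. For the last claim take $G=\emptyset$ and $b$ large. ∎

### 5.2 Excursions

A *cell of radius $R$* is a set of sites, each joined to one distinguished site by a path of length at most $R$ inside the set. It is *live* if it contains a spectator and all its loads are at most $d^3$.

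**Lemma 13.** *Fix disjoint cells, each of some radius $R\in[5,d^{3/2}]$. There is a random modification $\tilde\omega$ of $\omega$, again with law $\mathbb P$, such that $\tilde\eta_{\beta/2}=\eta_{\beta/2}$ and $\tilde\eta_0=\eta_0+\sum_{\mathcal C}Z_{\mathcal C}$. Given $\mathcal G$, all the vectors $Z_F$ and $Z_{\mathcal C}$ are independent. If $\mathcal C$ is live and has radius $R$, then*
$$O_{Z_{\mathcal C}}(x,y)\ge d^{-40R}\qquad\text{for all }x,y\in\mathcal C .$$

*Proof.* For distinct $z,x\in\mathcal C$, fix a self-avoiding path in $\mathcal C$ from $z$ to $x$, of length $k\le2R$. An *excursion* $e$ moves a particle along this path during $(-d^{-3},0)$, and back during $(0,d^{-3})$. It is *allowed* in $\omega$ if $\mathcal C$ is live and $z$ is a spectator.

Inserting an allowed excursion lowers no level of an existing jump. It changes the potential by $O(d^3)$ for a time at most $2d^{-3}$. Hence
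$$w(\omega+e)\ge c\,(J/2d)^{2k}w(\omega).$$
Define a Markov step that makes at most one change.

- It inserts each allowed excursion with density $d^{-16R}(J/2d)^{2k}$ in the jump times.
- From a trajectory $\omega+e$ with $e$ allowed in $\omega$, it removes $e$ with probability $d^{-16R}(J/2d)^{2k}w(\omega)/w(\omega+e)\le Cd^{-16R}$.

We have $|\mathcal C|\le(2d+1)^R$, so at most $|\mathcal C|^2(d^3+4)^{4R}\le d^{15R}$ excursions can be removed. The step is thus well defined, and it makes no change with probability at least $1/2$. It satisfies detailed balance. It reads only jumps and occupations at sites of $\mathcal C$, and it changes no other site. Applying it independently in all cells gives $\tilde\omega$.

Every site of a removable excursion has at least two jumps in the window, so it is not active. By (2), the set of removable excursions and their removal probabilities are $\mathcal G$-measurable. So are the insertion densities. The law of the change $Z_{\mathcal C}$ at time zero, given $\omega$ and the active marks, therefore depends only on $\mathcal G$. This proves independence.

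Finally, let $z$ be a spectator of a live cell. For $x\ne z$, the value $Z_{\mathcal C}=\mathbb 1_x-\mathbb 1_z$ has probability at least
$$d^{-16R}(J/2d)^{2k}(d^{-3k}/k!)^2\ge d^{-40R}.$$
The bound $d^{-40R}$ also holds for $x=z$. Take $\zeta=-\mathbb 1_z$ in the definition of the overlap. ∎

### 5.3 Choice of the Cells

Fix a geodesic $0=z_0,\dots,z_n$ in the coarse torus with $n\ge\sqrt L$. Note that $n\le dL\le L^2$. All estimates below are uniform in this geodesic. *Column $t$* consists of the boxes with horizontal position $z_t$ and second coordinate $0$. The *middle* columns are $n_*=\lfloor(n-1)/2\rfloor$ and $n_*+1$.

We sample *centres*, independently of $\omega$, in rounds indexed by a box $F$ and a scale $j$. First come the rounds $(F,m)$ for all boxes of all columns, from the middle outwards. Then, for $j=m-1,\dots,0$, come the rounds $(F,j)$ for the boxes of columns $0$ and $n$. Round $(F,j)$ proceeds as follows.

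1. A site is *blocked* if it lies within distance $2R_i$ of an earlier centre of some scale $i$.
2. Each unblocked site of $F$ becomes a *candidate* independently with probability $d^{-7R_j}$.
3. If there are more than $d^{-6R_j}|F|$ candidates, the round is discarded. Otherwise, each candidate with no other candidate within distance $2R_j$ becomes a centre.

In any round, the number of blocked sites in $F$ is at most
$$\sum_i(2d+1)^{4R_i}d^{-6R_i}|F|\le|F|/d .$$

The *ball* of a centre of scale $j$ is its ball of radius $R_j$ inside the hyperplane $\{x_2=0\}$. The balls are disjoint. Outside the middle columns, we use them as cells.

In the middle we use *junctions* instead. For two middle boxes with the same vertical position, take the smallest rectangular block containing both and shift it by $e_2$. Together with the centres in the two boxes, it forms a cell of radius $2\ell d$. This cell is live if one of the two shifted boxes is good and contains a spectator. By Proposition 11 and the thinning estimates, that has probability $1-o(1)$.

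All these cells are disjoint. We apply Lemma 13 to them, and we add the centres to $\mathcal G$.

For a constant $\delta\in(0,\frac12)$ put
$$\delta_j=\frac\delta{(j+1)^2},\qquad K_j=\delta_j^{-501R_j}\le(\log d)^{C2^j}.$$
For $V\subset F$, let $G_j(V)$ be the set of $x\in V$ that have at least $d^{40R_j}$ *exits*. An exit of $x$ is a centre $y\in V$ of round $(F,j)$ whose ball is live and which satisfies $O_F(x,y)\ge1/K_j$.

**Lemma 14.** *Condition on $\omega$, the active marks, and all rounds before $(F,j)$. If $F$ is good and $V\subset F$ is fixed, then with probability at least $1-1/d$,*
$$\mathcal E(G_j(V))\ge\mathcal E(V)-5\delta_j|F| .$$

*Proof.* Write $R=R_j$. Remove from $V$ the blocked sites, the exceptional sites of (G3), and the sites with fewer than $2\sqrt d$ neighbours in $D_F\cup D'_F$. This lowers $\mathcal E$ by $O(d^{-1/2})|F|$. Each remaining site has a spectator within distance $2$, so its ball would be live.

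Apply Lemma 10 to the remaining set, with $\delta_j$ and $k=500R$. The steps of a closed walk can be paired into opposite ones. Together with Cauchy–Schwarz this gives
$$(P^k)_{xy}\le(P^k)_{00}\le(k/2d)^{k/2}\le(Cd^{-1/5})^k .$$
Hence each $x\in V'$ has at least $d^{60R}$ remaining sites $y$ with $O_F(x,y)\ge\delta_j^{k+1}/2\ge1/K_j$.

Among these choose $d^{55R}$ sites at mutual distance greater than $4R$. They are isolated candidates independently, each with probability at least $d^{-7R}/2$. By Chebyshev's inequality, fewer than $d^{40R}$ of them are isolated candidates with probability at most $d^{-R}$. The round is discarded with probability at most $d^{-R}$. Since $R\ge5$, Markov's inequality shows that $|V'\setminus G_j(V)|\le|F|/d$ with probability at least $1-1/d$. ∎

### 5.4 Crossing the Torus

Split the vertical coordinates $3,\dots,d_1$ into $2r$ groups of size $g$. Let $\Sigma$ consist of the coordinate vectors of the first group. Assign $2^j$ further groups to each $j=0,\dots,m$. Let $\Sigma_j$ be the set of the $g^{2^j}$ sums containing one coordinate vector from each of these groups.

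Let $(u_t)$ be an independent random walk from $0$, with steps uniform in $\Sigma_m$. Put $t^\circ=\min(t,n-t,n_*)$. Given $u$, the *node* $(t,s)$ is the box
$$F_0+z_t+u_{t^\circ}+se_1,\qquad1\le t\le n-1,\quad0\le s<L/2 .$$
The *successors* of a node outside the middle are the nodes $(t',s')$ with $t'$ one step closer to the middle and $|s'-s|\le1$.

We attach a set $G\subset F$ to each node $F$, from the middle outwards. The node is *open* if $\mathcal E(G)\ge c_0|F|/2$.

- For a good middle node with $s=0$ and a live junction, $G=G_m(F)$.
- For a good node with an open successor, let $G'$ be the set of the lowest such successor. Put $G=G_m(\{y\in F:\operatorname{dist}(y,G')\le R_m\})$.
- In all other cases, $G=\emptyset$.

We use the bounded differences inequality [18]: if $f$ is a function of $k$ independent variables, and changing one of them changes $f$ by at most $\ell$, then $\mathbb P(|f-\mathbb Ef|\ge t)\le2e^{-2t^2/(k\ell^2)}$. Apply it to the distance from $G'$. Since $|G'|\ge c_0|F|/2$ and $r^2/d\to\infty$, all but $o(|F|)$ sites of the box of $G'$ are within distance $r$ of $G'$. So if $F$ is a translate of that box by at most $4r$, then
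$$|\{y\in F:\operatorname{dist}(y,G')>R_m\}|=o(|F|).\tag{8}$$

**Lemma 15.** *Uniformly in $u$, the nodes $(1,0)$ and $(n-1,0)$ are open with probability $1-o(1)$.*

*Proof.* We treat the columns $1\le t\le n_*$; the other half is identical. By Lemmas 12 and 14, $(n_*,0)$ is open with probability $1-o(1)$.

Call a node *obstructed* if it is not good, or if it has an open successor but is not open. Since $\delta_m\to0$, Lemma 14 and (8) show that a good node is obstructed with probability at most $1/d$, given all earlier rounds. With Proposition 11, obstruction is rare, say with parameter $p$.

We now use the Lipschitz percolation argument of [8]. Consider walks on $\{1,\dots,n_*\}\times\mathbb N$ that start anywhere at height $0$. A walk may step from $(t,s)$ to $(t\pm1,s-1)$. It may step to $(t,s+1)$ only if $(t,s)$ is an obstructed node. Let $s_t$ be the greatest height reachable in column $t$. Then $(t,s_t)$ is not obstructed, and $|s_{t+1}-s_t|\le1$.

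At most $3^k$ self-avoiding walks of length $k$ end in a given column, and each needs at least $k/2$ obstructed nodes. So $\mathbb P(s_t\ge h)\le\sum_{k\ge h}(3\sqrt p)^k$. With probability $1-o(1)$ we therefore have $s_1=s_{n_*}=0$ and $s_t<L/2$ for all $t$. If also $(n_*,0)$ is open, then all nodes $(t,s_t)$ are open, by downward induction. ∎

### 5.5 Reaching Typical Sites

The cost $K_m$ diverges with $d$. To obtain the exact condensate density, a chain must start at bounded cost near a typical point. We achieve this by passing through the smaller scales. Let
$$\mathcal U=F_0+\Sigma+\Sigma_0+\dots+\Sigma_{m-1},$$
which is a union of boxes in column $0$. The *$j$-line* of a site of $\mathcal U$ consists of the $g^{2^j}$ sites obtained by varying its $\Sigma_j$ component. We define sets $\mathcal U_m\supset\dots\supset\mathcal U_0$.

If $(1,0)$ is not open, let $\mathcal U_m=\emptyset$. Otherwise let $G'$ be its set, and let $\mathcal U_m$ be the union of $G_m(\{y\in F:\operatorname{dist}(y,G')\le R_m\})$ over the good boxes $F\subset\mathcal U$.

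For $j<m$, let $V_j$ consist of the sites of $\mathcal U_{j+1}$ whose $j$-line has at least a fraction $\delta_j$ of its sites in $\mathcal U_{j+1}$. Put $\mathcal U_j=\bigcup_FG_j(V_j\cap F)$.

We have $|\mathcal U_{j+1}\setminus V_j|\le\delta_j|\mathcal U|$. Lemmas 14 and 15, together with (8), give
$$\mathbb E\big[\mathcal E(\mathcal U)-\mathcal E(\mathcal U_0)\big]\le\Big(7\sum_j\delta_j+o(1)\Big)|\mathcal U|\le(12\delta+o(1))|\mathcal U| .$$
Let $c_1=\tau J\alpha^2/128$. By Lemma 12 we can choose $b$ large, and then $\delta$ small, so that
$$\mathbb E\sum_{F\subset\mathcal U}|D_F\setminus\mathcal U_0|\le\varepsilon c_1|\mathcal U| .\tag{9}$$
The same construction in $z_n+\mathcal U$, using the node $(n-1,0)$, gives sets $\mathcal U_j'$.

Choose $f,f'\in F_0$ and $h\in\Sigma_0+\dots+\Sigma_{m-1}$ uniformly and independently. Put $x=f+h$ and $y=z_n+f'+h$. We speak of *success* if
$$|\mathcal U_0\cap(x+\Sigma)|\ge c_1g\qquad\text{and}\qquad|\mathcal U'_0\cap(y+\Sigma)|\ge c_1g .$$
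By Propositions 7 and 11(a), at least $\tau J\alpha^2g$ clean jumps leave $x+\Sigma$, with probability at least $1-2\varepsilon-o(1)$. With conditional probability $1-o(1)$, at least $2c_1g$ of them are active. By (9), the probability that more than $c_1g$ of these start outside $\mathcal U_0$ is at most $\varepsilon$. The same holds at $y$. Hence
$$\mathbb P(\text{success})\ge1-7\varepsilon .\tag{10}$$

### 5.6 Conclusion of the Proof

**The random chain.** Fix $x$, $y$ and $\mathcal G$, and draw $u$. On success, choose $X\in\mathcal U_0\cap(x+\Sigma)$ and $Y\in\mathcal U_0'\cap(y+\Sigma)$ uniformly and independently. We build half a chain from $X$.

At stage $j<m$, the current site lies in $\mathcal U_j$. Cross its box to a uniformly chosen exit. Then cross the ball of this exit to a uniformly chosen other site of $\mathcal U_{j+1}$ on the $j$-line of the exit.

From stage $m$ on, cross the current box to a uniformly chosen exit. Then cross its ball to a site of the next set $G'$, chosen by a fixed rule. Stop at an exit in the middle column.

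Build the other half from $Y$ independently, reverse it, and join the two halves through the junction. No box or cell is used twice, so this is a chain from $X$ to $Y$. At scale $j$, a box costs at most $K_j$ and a ball at most $d^{40R_j}$. The junction costs at most $d^{80\ell d}$.

**Intersections near the ends.** Take two independent copies of the construction, and consider the product of the costs of their shared boxes and cells. They can share a ball only after sharing the box of its centre. They then choose the same exit with probability at most $d^{-40R_j}$. So a shared box and the following ball contribute at most $2K_j$ in conditional expectation.

The box used at stage $j\le m$ differs from that of $X$ in exactly the components $\Sigma_0,\dots,\Sigma_{j-1}$. The two copies therefore share no box in column $0$ unless $X=\tilde X$. Once they separate, they share no further box in that column. They stay together at stage $i$ with conditional probability at most $2/(\delta_ig^{2^i})$. If $X=\tilde X$, the expected contribution of column $0$ is thus at most
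$$2K_0\sum_{j=0}^m\prod_{i<j}\frac{4K_{i+1}}{\delta_ig^{2^i}}\le4K_0 .\tag{11}$$
The same holds in column $n$. The constant $K_0$ does not depend on $d$.

**Intersections in between.** Let $\mathcal M$ be the number of $t\in[1,n_*]$ with $u_t=\tilde u_t$. Each value of $t^\circ$ occurs at most three times. Given $u$, $\tilde u$ and the choices in columns $0$ and $n$, the remaining expected contribution is at most
$$\Xi=(2K_m)^{3\mathcal M}\big(1+d^{80\ell d}\,\mathbb 1_{u_{n_*}=\tilde u_{n_*}}\big).$$
In one group of coordinates, the two walks agree at time $t\le L^2$ with probability at most $\min(1/g,Ct^{-1/2})$. For the first bound, condition on all steps but one. For the second, count the steps in half of the coordinates, which gives a binomial variable modulo $L$.

The $r$ groups are independent. Summing over $t$ and using the Markov property, we get $\mathbb P(\mathcal M\ge k)\le(Cg^{3-r})^k$. Since $K_m\le(\log d)^{Cr}$, it follows that $\mathbb E(2K_m)^{6\mathcal M}=1+o(1)$. Moreover, $n\ge e^{d/2}$ gives $\mathbb P(u_{n_*}=\tilde u_{n_*})\le e^{-dr/5}$. By Cauchy–Schwarz,
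$$\mathbb E\,\Xi=1+o(1).\tag{12}$$

**The coupling.** Average the laws $\pi_\gamma$ of Lemma 9 over the random chain, with contribution zero on failure. The total mass $q$ is the probability of success given $x,y,\mathcal G$. Let $\rho$ be the density of the first marginal, and let $\rho_{XY}$ be the part coming from the endpoints $X,Y$. By Lemma 9, (11) and (12),
$$\int\rho^2\le q^2+\Big(1+\frac{4K_0}{c_1g}\Big)^2\mathbb E\,\Xi-1=q^2+o(1),\qquad\int\rho_{XY}^2\le Qg^{-4},$$
where $Q$ does not depend on $d$. In particular, $\|\rho-1\|_1\le1-q+o(1)$. The same estimates hold for the second marginal.

For each $X,Y$, discard the part of the coupling where $\rho_{XY}$, or its analogue for the second marginal, exceeds $Q/(\varepsilon g^2)$. The total mass discarded is at most $2\varepsilon$. Map both families of vectors to the corresponding pairs $(\tilde\eta_0,\tilde\eta_{\beta/2})$, and average over $\mathcal G$. This gives a measure $\pi$ on $\Omega^2$.

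The measure $\pi$ is supported on pairs where $\sigma'$ arises from $\sigma$ by moving a particle from some $X\in x+\Sigma$ to some $Y\in y+\Sigma$. On such pairs $W(\sigma',\sigma)\ge(\alpha g)^{-2}$. Since $\tilde\omega$ has law $\mathbb P$,
$$\pi(\sigma,\sigma')\le\frac Q{\varepsilon g^2}\min\{\nu(\sigma),\nu(\sigma')\}\le\frac{Q\alpha^2}\varepsilon\,\Psi(\sigma')W(\sigma',\sigma)\Psi(\sigma).$$
By (10), each marginal of $\pi$ is within $9\varepsilon+o(1)$ of $\nu$, on average over $x$ and $y$. Lemma 8 shows that $\langle W\rangle\ge1-36\varepsilon-o(1)$ on average. With Proposition 7,
$$\mathbb E_{x,y}\|(B_x-B_y)\Psi\|^2\le72\varepsilon\alpha^2+o(1).\tag{13}$$

**All directions.** Average (13) over the endpoint $z_n$ in the coarse torus. Endpoints with $n<\sqrt L$ form a fraction $o(1)$. The law of $y-x$ is then within $o(1)$ of the uniform law on the horizontal subtorus. Since $\varepsilon$ was arbitrary, the function $\Delta(z)=\|(B_0-B_z)\Psi\|$ tends to zero in mean square over that subtorus.

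The function $\Delta$ is subadditive and invariant under permutations of the coordinates. Since $d_1\le d/2$, a uniform point of $\Lambda$ is the sum of independent uniform points of two permuted copies of the horizontal subtorus. Hence $\Delta$ tends to zero in mean square over $\Lambda$. By (5), $\varrho_{d,L}\to\alpha^2$. ∎

## 6 Proof of Theorem 2

### 6.1 Exponential Decay

We prove an inequality of Simon–Lieb type [16]. Let $T>0$, and let $t$ be an annihilation mark in $\mathcal X$. A pairing compatible with the constant colouring joins $t$ to a creation mark $s$. It remains compatible when both $s$ and $t$ are recoloured. Lemma 4 therefore gives
$$I(\emptyset)I(\mathcal X)\le\sum_{s\text{ creation}}I(\{s,t\})\,I(\mathcal X\setminus\{s,t\}).\tag{14}$$

For $0<t<\beta$ let $G_{xy}(t)=Z^{-1}\operatorname{Tr}(e^{-(\beta-t)H}a_xe^{-tH}a_y^*)\ge0$. Its analogue for an isolated site is
$$G^0(t)=\sum_nq_n(n+1)e^{-t(Un-\mu)},$$
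which we extend periodically. We have $\int_0^\beta G^0=\chi$, and $G^0\le\bar n+1$ by convexity.

Expand $ZG_{xy}(t)$ in the hopping. Each term is a product of one-site traces. Apply (14) to the trace at $x$. The mark $s$ is either the external creation operator, which requires $x=y$, or the arrival of a jump from a neighbour $z$. In the second case, removing it leaves an annihilation operator at $(z,s)$. Resumming gives
$$G_{xy}(t)\le\delta_{xy}G^0(t)+J\sum_zP_{xz}\int_0^\beta G^0(t-s)\,G_{zy}(s)\,ds .$$
The finite matrix $\bar G_{xy}=\sup_tG_{xy}(t)$ thus satisfies $\bar G\le(\bar n+1)\mathbb 1+J\chi P\bar G$ entrywise. Iterating,
$$\bar G_{xy}\le(\bar n+1)\sum_{k\ge|x-y|}(J\chi)^k .$$
This proves the bound for $T>0$. The case $T=0$ follows by taking the limit at fixed $\Lambda$.

### 6.2 The Mott Plateau

Let $T=0$. Write $a=a_++a_-$ with $a_+=a\mathbb 1_{\mathcal N>n_0}$. Entrywise in the occupation basis,
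$$[a_+,a^*]\le n_0+1,\qquad[a_+,a]\le0,\qquad[a_-,a^*]\ge-n_0,\qquad[a_-,a]\ge0 .$$
Hence, again entrywise and with $B_x=\sum_yP_{xy}a_y$,
$$[a_{+,x},H]\ge(Un_0-\mu)\,a_{+,x}-J(n_0+1)B_x,$$
$$[a_{-,x},H]\le-(\mu-U(n_0-1))\,a_{-,x}+Jn_0B_x .$$

For $J>0$, the $N$-particle ground state $\psi_N$ is unique and strictly positive. Suppose that $E_{N+1}=E_N$. Then both commutators vanish between $\psi_N$ and $\psi_{N+1}$. The numbers $k_\pm=\sum_x\langle\psi_N,a_{\pm,x}\psi_{N+1}\rangle$ have a positive sum $k$, and they satisfy
$$k_+\le\frac{J(n_0+1)}{Un_0-\mu}\,k,\qquad k_-\le\frac{Jn_0}{\mu-U(n_0-1)}\,k ,$$
with $k_-=0$ if $n_0=0$. Adding these gives $J\chi\ge1$.

So none of the differences $E_{N+1}-E_N$ vanishes for $0<J<1/\chi$. By continuity, each has the same sign as at $J=0$, where it equals $U\lfloor N/|\Lambda|\rfloor-\mu$. This is negative for $N<n_0|\Lambda|$ and positive otherwise. The unique ground state of $H$ is therefore $\psi_{n_0|\Lambda|}$. ∎
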